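\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\dimel}{\dim_{\mathrm{el}}}
\newcommand{\hirsch}{\mathbf{h}}
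\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\title{Nuclear dimension and groups of finite Hirsch length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite nuclear dimension passes to twisted crossed products by elementary amenable groups of finite Hirsch length, with no hypothesis on the action or on the ideal structure. In particular, a twisted group C*-algebra of an elementary amenable group of Hirsch length $h$ has nuclear dimension at most $2h+3$. This answers a question of Hirshberg and Wu and proves one direction of a conjecture of Eckhardt and Wu. The other direction is false: we construct a two-generator elementary amenable group of infinite Hirsch length whose C*-algebra has nuclear dimension at most $5$. We show that the conjecture becomes true once subgroups are taken into account.
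\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Nuclear dimension is the covering dimension for C*-algebras introduced by Winter and Zacharias \cite{WZ}, and its finiteness is the regularity hypothesis in the classification of simple nuclear C*-algebras. Finiteness is preserved by ideals, quotients, extensions and tensor products. Crossed products are missing from this list. Bounds are known for actions with Rokhlin-type properties \cite{HWZ,SWZ}, for arbitrary actions of finitely generated virtually nilpotent groups on commutative algebras \cite{HW17,HW23}, and, by way of Jiang--Su stability, for actions on simple algebras \cite{OA1,OA3,Gar}. To our knowledge the general problem has been open even for the groups $\Z/2\Z$ and $\Z$.

Group C*-algebras are a natural test, since they are built by iterated crossed products and are far from simple. Hirshberg and Wu asked in \cite{HW17} whether $C^*(G)$ has finite nuclear dimension when $G$ is virtually polycyclic, and more generally when $G$ is elementary amenable with finite Hirsch length $\hirsch(G)$. Building on the virtually nilpotent case \cite{EGM}, Eckhardt and Wu \cite{EW} answered the first question, with a bound that is superexponential in $\hirsch(G)$. They also treated certain wreath products and proposed the following.

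\begin{conjecture*}[Eckhardt--Wu]
For $G$ finitely generated and elementary amenable, the conditions $\hirsch(G)<\infty$ and $\dimnuc(C^*(G))<\infty$ are equivalent.
\end{conjecture*}

We settle both directions. The positive one follows from a general permanence theorem. Define the \textbf{elementary dimension} $\dimel(A)$ of a separable C*-algebra $A$ as the supremum of the covering dimensions of the spectra of its continuous trace subquotients, with value $0$ if there are none. Then $\dimel(A)\le\dimnuc(A)$.

\begin{thmx}\label{thm:A}
Let $A$ be a separable C*-algebra of finite nuclear dimension, and let $(\alpha,\omega)$ be a twisted action on $A$ of a countable elementary amenable group $G$ of finite Hirsch length. Then
\[
\dimnuc(A\rtimes_{\alpha,\omega}G)\le 2\bigl(\dimel(A)+\hirsch(G)\bigr)+3 .
\]
\end{thmx}

For the trivial group, this says that the nuclear dimension of $A$ is either infinite or lies between $\dimel(A)$ and $2\dimel(A)+3$. For $A=\C$ we obtain the following.

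\begin{thmx}\label{thm:B}
For every elementary amenable group $G$ and every circle-valued $2$-cocycle $\sigma$ on $G$, we have $\dimnuc(C^*(G,\sigma))\le 2\hirsch(G)+3$.
\end{thmx}

There is no restriction on the locally finite normal subgroups of $G$. Thus Theorem~\ref{thm:B} applies to the Houghton groups, and to all wreath products of a finite group by a polycyclic group. By \cite{W12}, when $G$ is countable with $\hirsch(G)<\infty$, every infinite-dimensional simple quotient of $C^*(G,\sigma)$ absorbs the Jiang--Su algebra $\mZ$.

Theorem~\ref{thm:A} also refutes the other direction of the conjecture.

\begin{thmx}\label{thm:C}
There is a two-generator elementary amenable group $G$ with $\hirsch(G)=\infty$ and $\dimnuc(C^*(G))\le5$.
\end{thmx}

Finite Hirsch length nevertheless has a characterization in terms of nuclear dimension.

\begin{thmx}\label{thm:D}
For a countable elementary amenable group $G$, the following are equivalent:
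\begin{enumerate}
\item $G$ has finite Hirsch length.
\item $\sup_{H\le G}\dimnuc(C^*(H))<\infty$.
\item Every crossed product by $G$ of a separable C*-algebra of finite nuclear dimension has finite nuclear dimension.
\end{enumerate}
\end{thmx}

\subsection{Outline of Proof}
The main case is a unital algebra $A$ with an action of a finite group or of $\Z$. We write $1=s+T$, where $s$ and $T$ are invariant central sequences in $A$. Multiplication by $s$ on $A\rtimes G$ will have approximations with a bounded number of colors, and $T$ will support an invariant central copy of $\mZ$. We depend here on two recent preprints of OpenAI \cite{OA1,OA2}, quoted in Theorem~\ref{thm:quoted}. The first shows that $T$ then costs two colors. The second produces copies of $\mZ$ from algebras without characters.

The sequence $s$ has to cover all continuous trace subquotients of $A$. There may be infinitely many, entangled in the ideal lattice, and the usual extension estimate adds colors for each one. Better estimates are known for special extensions; see \cite{EFS}. Our key tool is a union theorem (Proposition~\ref{prop:thin}), by which any number of approximations with $k$ colors can be merged into one with $2k$ colors. Each new block is attached to the earlier blocks of its color as an edge of a one-dimensional noncommutative CW complex. The idea is related to the saturated unions of Bell and Dranishnikov \cite{BD} and to Winter's treatment of subhomogeneous algebras \cite{W04}.

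After a modification of $s$, the central sequences supported by $T$ form an algebra without characters. We then pass from this algebra to invariant elements by taking tensor powers. Each tensor power enlarges $s$, but by the union theorem it does not increase the number of colors. For finite groups this step is short. For $\Z$ we construct invariant matrix units with tracially small defect, and absorb the defect using recurrence in the circle.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} contains preliminaries and Section~\ref{sec:union} the union theorem. Section~\ref{sec:commutants} treats relative commutants. We construct $s$ in Section~\ref{sec:elementary} and the invariant copy of $\mZ$ in Section~\ref{sec:admissible}. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:bounds}, and Theorems~\ref{thm:C} and~\ref{thm:D} in Section~\ref{sec:infinite}.

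\section{Preliminaries}\label{sec:prelim}

\subsection{Nuclear dimension}
Order zero maps are always completely positive and contractive (c.p.c.). We use their structure theorem and functional calculus \cite{WZoz}, and the permanence properties in \cite[Section~2]{WZ}. Cones over finite-dimensional algebras are projective. Hence order zero maps with finite-dimensional domain can be lifted, and approximate ones can be corrected. The same holds for square-zero contractions, which correspond to order zero maps on $M_2$. A separable $C(Y)$-algebra $A$, with $Y$ compact metrizable, satisfies
\begin{equation}\label{eq:field}
\dimnuc(A)+1\le(\dim Y+1)\sup_{y\in Y}(\dimnuc(A_y)+1);
\end{equation}
see \cite[Lemma~2.2]{EW}. All tensor products are maximal and carry the diagonal action.

\begin{theorem}\label{thm:quoted}\leavevmode
\begin{enumerate}
\item \textup{\cite{OA1}} Every separable nuclear C*-algebra $B$ satisfies $\dimnuc(B\otimes\mZ)\le1$.
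\item \textup{\cite{OA2}} A nonzero unital separable C*-algebra is $\mZ$-stable if and only if its central sequence algebra has no characters. In particular, $D^{\otimes\infty}$ is $\mZ$-stable whenever $D$ is unital, separable and has no characters.
\item \textup{\cite{HW23}; see \cite[Theorem~5.1 and (5.1)]{EW}.} If $\Z$ acts on a separable C*-algebra $A$, and acts freely on a second countable locally compact Hausdorff space $U$, then
\[
\dimnuc\bigl((A\otimes C_0(U))\rtimes\Z\bigr)+1\le9(\dim U+1)(\dimnuc(A)+1).
\]
\item \textup{\cite[Theorem~A]{SW}} Let $M$ be a von Neumann algebra with separable predual that absorbs the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$. Every action $\alpha$ of a countable amenable group on $M$ is cocycle conjugate to $\alpha\otimes\mathrm{id}_{\mathcal R}$.
\end{enumerate}
\end{theorem}

\subsection{Hirsch length}\label{sec:hirsch}
Elementary amenable groups are obtained from finite and abelian groups by extensions and directed unions \cite{Chou}. Hillman's Hirsch length \cite{Hil} vanishes on finite groups, equals $1$ on $\Z$, is additive in extensions, and takes directed unions to suprema. If $\hirsch(G)<\infty$, then by \cite{HL,Weh} there are normal subgroups $\Lambda\le N\le H$ of $G$ with $\Lambda$ locally finite, $N/\Lambda$ torsion-free nilpotent, $H/N$ free abelian of finite rank, and $G/H$ finite.

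\subsection{Sequence algebras}
For $B$ unital and separable, put $B_\infty=\ell^\infty(B)/c_0(B)$ and $F(B)=B_\infty\cap B'$. Let $x^{(m)}\in B_\infty$ be a bounded sequence with uniformly bounded representatives. A \textbf{diagonal} is the class of $(x^{(m)}_{r(m)})_m$. We say that a \textbf{fast diagonal} has a property if this holds for all sufficiently rapidly growing $r$. If $x^{(m)}=x$ for all $m$, we speak of a \textbf{fast copy} of $x$. For fixed $r\to\infty$, copying is an endomorphism of $B_\infty$ that fixes $B$ and commutes with automorphisms of $B$.

A fast diagonal of elements of $F(B)$ commutes with any separable subset of $B_\infty$ given in advance. A fast diagonal of elements fixed by a countable group of automorphisms of $B$ is again fixed. We also use Kirchberg's \textbf{$\eps$-test} (see \cite{KR}): countably many conditions of the form $\lim_nf_n(x_n)=0$ on a sequence $(x_n)$ can be met simultaneously if any finitely many of them can be met up to an arbitrarily small error.

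\begin{definition}
A positive contraction $s=(s_n)\in F(B)$ is \textbf{$k$-colored} if there are finite-dimensional algebras $E_{j,n}$, c.p.c.\ maps $\psi_{j,n}\colon B\to E_{j,n}$ and order zero maps $\varphi_{j,n}\colon E_{j,n}\to B$ such that
\[
\Bigl\|s_nb-\sum_{j=1}^k\varphi_{j,n}\psi_{j,n}(b)\Bigr\|\to0\qquad(b\in B).
\]
\end{definition}

Thus $1$ is $k$-colored if and only if $\dimnuc(B)<k$. By projectivity and the $\eps$-test, $s$ is $k$-colored if $b\mapsto sb$ factors as a c.p.c.\ map into an algebra of nuclear dimension less than $k$, followed by an order zero map into $B_\infty$.

\begin{lemma}\label{lem:normal}
A $k$-colored element is a sum of $k$ positive elements $h\in F(B)$ of the following form. There are finite-dimensional algebras $E_n$, c.p.c.\ maps $\psi_n\colon B\to E_n$ and order zero maps $\varphi_n\colon E_n\to B$ such that the induced map $\psi\colon B\to\mM=\prod E_n/\bigoplus E_n$ has order zero and
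\begin{equation}\label{eq:normal}
\varphi\psi(b)=hb,\qquad b\,\varphi(\psi(1)y)=\varphi(\psi(b)y)\qquad(b\in B,\ y\in\mM).
\end{equation}
\end{lemma}

\begin{proof}
Fix one color of $s$. Discard the simple summands of $E_n$ on which $\varphi_n$ vanishes, and on each other summand move the norm of $\varphi_n$ into $\psi_n$. Then $\varphi$ is isometric. The map $\varphi\psi$ is dominated by $b\mapsto s^{1/2}bs^{1/2}$. By Arveson's Radon--Nikodym theorem it has the form $b\mapsto hb$, where $h=\varphi\psi(1)$ commutes with $B$. For orthogonal $a,b\ge0$ we get $\varphi(1)\varphi(\psi(a)\psi(b))=h^2ab=0$, so $\psi(a)\psi(b)=0$. For the last identity, multiply $b\varphi(\psi(1))=\varphi(\psi(b))$ on the right by the image of $y$ under the supporting homomorphism of $\varphi$.
\end{proof}

\subsection{Charts}\label{sec:charts}
Let $A$ be separable, with an action $\alpha$ of a countable group $G$. A \textbf{chart} of $A$ is a set of irreducible representations of the form
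\[
Y=\{\pi:\pi(I)=0,\ \pi(p)\ne0\},
\]
where $I$ is an ideal and $p\in A/I$ is a projection with $p(A/I)p$ commutative. We view $Y$ as a locally closed subset of $\Prim(A)$. It is compact and metrizable, with $p(A/I)p\cong C(Y)$. Closed subsets and $G$-translates of charts are charts.

We always take $I=\bigcap_{\pi\in Y}\ker\pi$ and write $A(Y)=L/I$ for the ideal generated by $p$. This is a continuous trace algebra with spectrum $Y$, and the ideals $I,L$ depend only on $Y$. Conversely, the spectrum of any continuous trace subquotient is a countable union of charts. By the countable sum theorem of dimension theory, $\dimel(A)$ is the supremum of the dimensions of charts. It is unchanged by unitization and by Morita equivalence.

Fix a continuous $f_0\colon[0,1]\to[0,1]$ that is $0$ on $[0,\frac13]$ and $1$ on $[\frac23,1]$. For a positive contraction $a$, the irreducible representations $\pi$ for which $\pi(f_0(a))$ is a rank one projection form a chart $Y_a$. Let $\mY$ be the family of the $Y_a$, where $a$ runs through a countable, dense, $G$-invariant set of positive contractions. Every irreducible representation whose image contains the compact operators lies in a member of $\mY$.

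Now let $A$ be unital. For $x=(x_n)\in F(A)$ and a chart $Y$, there is a unique element $x|_Y=(f_n)\in C(Y)_\infty$ with $\|(x_n-f_n)y\|\to0$ for all $y\in A(Y)$, namely $f_n=px_np$. This defines a unital homomorphism $F(A)\to C(Y)_\infty$, compatible with closed subsets and translates. Its kernel is denoted by $J_Y$.

\begin{lemma}\label{lem:charts}\leavevmode
\begin{enumerate}
\item The homomorphism $F(A)\to C(Y)_\infty$ is surjective.
\item If $Y,Y'$ are charts and $x|_Z=0$ for every compact $Z\subseteq Y\cap Y'$, then $x\in J_Y+J_{Y'}$.
\item Let $J$ be the intersection of the ideals $J_Y$ over a countable invariant family of charts, and let $C\subseteq F(A)$ be a separable invariant subalgebra. There is an invariant positive contraction $e\in J\cap C'$ that acts as a unit on $C\cap J$. Hence $x+J\mapsto(1-e)x$ is an equivariant order zero map $C/(C\cap J)\to F(A)$.
\end{enumerate}
\end{lemma}

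\begin{proof}
(1) Let $(f_n)$ be a bounded sequence in $C(Y)$, and let $(u_n)$ be an approximate unit of $A(Y)$ that is quasicentral in $A/I$. Then $(f_nu_n)$ is a central sequence in $A/I$. Lift it to $A$ and multiply by $1-v_{m(n)}$, where $(v_m)$ is a quasicentral approximate unit of $I$ and $m(n)$ grows fast.

(2) Write $A(Y')=L'/I'$. The image of $L\cap L'$ in $A/(I+I')$ is the continuous trace algebra over $Y\cap Y'$, so $\dist(x_ny,I+I')\to0$ for $y\in L\cap L'$. Running slowly through quasicentral approximate units of $L$ and $L'$ gives $u,u'\in F(A)$ with $u|_Y=1$, $u'|_{Y'}=1$ and $xuu'\in(I+I')_\infty$. Running fast through one for $I$ gives $v\in F(A)\cap I_\infty$ with $(1-v)xuu'\in I'_\infty$. Each term of
\[
x=x(1-u)+xu(1-u')+vxuu'+(1-v)xuu'
\]
lies in $J_Y$ or in $J_{Y'}$.

(3) The ideal $C\cap J$ has an approximate unit that is quasicentral in $C$ and asymptotically invariant. Membership in $J$ consists of countably many conditions, so the $\eps$-test applies.
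\end{proof}

\section{A union theorem}\label{sec:union}

A \textbf{one-dimensional NCCW complex} is an algebra
\[
R=\{(x,f)\in F_0\oplus C([0,1],F_1):f(0)=\beta_0(x),\ f(1)=\beta_1(x)\},
\]
where $F_0,F_1$ are finite-dimensional and $\beta_0,\beta_1\colon F_0\to F_1$ are unital homomorphisms. Its nuclear dimension is at most one \cite{W04}. We need two theorems of Eilers, Loring and Pedersen \cite[6.2.2 and 8.2.2]{ELP}. First, $R$ is semiprojective. Second, if the ordered $K_0$-group of a two-dimensional NCCW complex has only torsion infinitesimals, then every homomorphism from that complex to $\prod E_n/\bigoplus E_n$, with the $E_n$ finite-dimensional, lifts to $\prod E_n$. The second theorem applies to the unitization of the cone $C_0((0,1],R)$. This is a two-dimensional NCCW complex, with two-cell $C([0,1]^2,F_1)$, and its $K_0$-group is $\Z[1]$.

In this section $B$ is unital, separable and nuclear.

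\begin{definition}
For a finite set $\Omega\subseteq B$, put
\[
\nu(\Omega)=\inf_\Phi\max_{x\in\Omega}\dist(x,\Phi(R)),
\]
where $\Phi\colon R\to B$ ranges over unital homomorphisms from one-dimensional NCCW complexes. Call $\Omega$ \textbf{flat} if it lies in the image of such a $\Phi$. A positive element $h=(h_n)\in F(B)$ is \textbf{thin} if $\nu(\Omega\cup h_n\Omega')\to0$ for every flat $\Omega$ and every finite $\Omega'\subseteq B$. A sum of $k$ thin elements is \textbf{$k$-thin}.
\end{definition}

By separability, thinness can be tested on countably many pairs $(\Omega,\Omega')$.

\begin{lemma}\label{lem:thin}\leavevmode
\begin{enumerate}
\item A $k$-thin contraction is $2k$-colored.
\item Let $s$ and $s^{(m)}$, $m\ge1$, be $k$-thin contractions, and let $g\in F(B)$ be positive. If $s'$ is a fast diagonal of the $s^{(m)}$, then $s+gs'$ is $k$-thin. In particular, so is $s'$.
\end{enumerate}
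\end{lemma}

\begin{proof}
(1) If $h$ is a thin contraction, there are subalgebras $C_n\subseteq B$ of nuclear dimension at most one with $hB\subseteq\prod C_n/\bigoplus C_n$. Lift $b\mapsto hb$ to c.p.c.\ maps $B\to C_n$ by the Choi--Effros theorem, and compose with approximations of the $C_n$.

(2) Working one color at a time, we may assume $k=1$. Enumerate the test pairs as $(\Omega_l,\Omega'_l)$. For $l\le m$, choose a flat set $\Omega_{l,m}$ that contains $\Omega_l\cup s_m\Omega_l'$ up to $\nu(\Omega_l\cup s_m\Omega'_l)+1/m$. For large $r(m)$, thinness of $s^{(m)}$ gives $\nu(\Omega_{l,m}\cup s^{(m)}_{r(m)}g_m\Omega'_l)<1/m$ for all $l\le m$. Hence $\nu(\Omega_l\cup(s_m+s'_mg_m)\Omega'_l)\to0$ for each $l$. Finally, $s'$ commutes with $g$, so $s+gs'$ is positive.
\end{proof}

\begin{proposition}\label{prop:thin}
Every $k$-colored element of $F(B)$ is $k$-thin.
\end{proposition}

\begin{proof}
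Let $h$ be as in Lemma~\ref{lem:normal}, and let $\Phi\colon R\to B$ be a unital homomorphism from a one-dimensional NCCW complex. We construct such homomorphisms $R_n\to B$ whose images asymptotically contain both $\Phi(R)$ and $hB$.

\emph{Step 1: $R$ acts approximately on the blocks.} The order zero map $\psi\Phi$ corresponds to a homomorphism from the cone over $R$ to $\mM$, which lifts to $\prod E_n$. So there are homomorphisms $\pi_n\colon R\to E_n$ and positive elements $e_n\le\pi_n(1)$, commuting with $\pi_n(R)$, such that $\psi\Phi(a)=(e_n\pi_n(a))_n$. By \eqref{eq:normal},
\[
\sup_{\|y\|\le1}\|\Phi(a)\varphi_n(e_ny)-\varphi_n(\pi_n(a)e_ny)\|\to0\qquad(a\in R).
\]
Let $p_n$ be the spectral projection of $e_n$ for $[\delta_n,1]$. It commutes with $\pi_n(R)$, and if $\delta_n\to0$ slowly enough, the same limit holds with $p_n$ in place of $e_n$. Compression by $p_n$ does not change $\psi$, since $0\le\psi(b)\le\psi(1)$ for $0\le b\le1$. Replacing $E_n$ by $p_nE_np_n$, we may therefore assume that $\pi_n$ is unital and
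\begin{equation}\label{eq:module}
\sup_{\|y\|\le1}\|\Phi(a)\varphi_n(y)-\varphi_n(\pi_n(a)y)\|\to0\qquad(a\in R).
\end{equation}

\emph{Step 2: the action can be made exact.} Put $c_n=\varphi_n(1)$. By \eqref{eq:module} and its adjoint, $[\Phi(a),c_n]\to0$, and $\Phi(a)g(c_n)-g(\varphi_n)(\pi_n(a))\to0$ for every $g\in C_0((0,1])$. Let $g_n(t)=\min(t/\eps_n,1)$. If $\eps_n\to0$ slowly enough, then
\[
b_n(a):=g_n(\varphi_n)(\pi_n(a))+(1-g_n(c_n))^{1/2}\Phi(a)(1-g_n(c_n))^{1/2}\longrightarrow\Phi(a)
\]
for all $a\in R$. Put $\varphi_n'=(\varphi_n-\eps_n)_+$ and consider the unital C*-algebra
\[
N_n=\{(b,y)\in B\oplus E_n:b\varphi'_n(z)=\varphi'_n(yz),\ \varphi'_n(z)b=\varphi'_n(zy)\text{ for all }z\in E_n\}.
\]
It contains $(b_n(a),\pi_n(a))$. Hence $a\mapsto(\Phi(a),\pi_n(a))_n$ defines a unital homomorphism $R\to\prod N_n/\bigoplus N_n$. By semiprojectivity it lifts, for large $n$, to unital homomorphisms $(\Phi_n,\pi'_n)\colon R\to N_n$. In particular $\Phi_n\to\Phi$ pointwise.

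\emph{Step 3: attach an edge.} Let
\[
R_n=\{(a,f)\in R\oplus C([0,1],E_n):f(0)=\pi'_n(a)\}.
\]
The representation $\pi_n'$ is finite-dimensional, so it factors through $F_0$ and finitely many point evaluations. Subdividing $R$ at those points shows that $R_n$ is a one-dimensional NCCW complex. Let $\tilde\varphi_n\colon C_0((0,1],E_n)\to B$ be the homomorphism associated with $\varphi'_n$. By the definition of $N_n$, the map
\[
(a,f)\longmapsto\Phi_n(a)+\tilde\varphi_n(f-\pi_n'(a))
\]
is a unital homomorphism $R_n\to B$. Its image contains $\Phi_n(R)$ and $\varphi'_n(E_n)$. Since $\|\varphi_n'-\varphi_n\|\le\eps_n$ and $hb=\varphi\psi(b)$, this finishes the proof.
\end{proof}

\section{Relative commutants}\label{sec:commutants}

In this section $A$ is unital and separable with $d=\dimnuc(A)<\infty$, and $S\subseteq A_\infty$ is a unital separable subalgebra with $\dimnuc(S)\le n$. Put $K=(n+1)(d+1)$.

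A sequence of irreducible representations of $A$ and a free ultrafilter $\omega$ give a representation $\pi_\omega$ of $A_\infty$ on the ultraproduct of the Hilbert spaces. If $\pi_\omega(S)$ contains the projection onto a unit vector $\xi$, then $\xi$ is a joint eigenvector for $A_\infty\cap S'$. We call the resulting characters of $A_\infty\cap S'$ \textbf{spatial}.

The following factorization is essentially due to Robert and Tikuisis \cite{RT}. We include the construction because we need its last assertion.

\begin{lemma}\label{lem:RT}
Let $C\subseteq A_\infty\cap S'$ be a separable subalgebra. There are algebras $\mM_1,\dots,\mM_K$, each of the form $\prod_lE_l/\bigoplus_lE_l$ with $E_l$ finite-dimensional, and order zero maps
\[
C\xrightarrow{\ \psi_i\ }\mM_i\xrightarrow{\ \varphi_i\ }A_\infty\cap S'
\]
such that $\sum_i\varphi_i\psi_i$ is the inclusion. If $t\in C$ is killed by every spatial character, we can arrange that each $\psi_i(t)$ is represented by a sequence vanishing on all one-dimensional summands.
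\end{lemma}

\begin{proof}
Fix a finite set $\Omega\subseteq S$ and $\delta>0$. Lemma~\ref{lem:normal}, applied to $1\in F(S)$, gives $n+1$ pairs of maps $S\xrightarrow{\psi}E\xrightarrow{\varphi}S$ with the following properties. The elements $\varphi\psi(1)$ sum to $1$ within $\delta$, and for $b\in\Omega$ both $b\,\varphi\psi(1)$ and $\varphi\psi(1)\,b$ are within $\delta^2$ of $\varphi\psi(b)$.

Consider one pair. Let $\sigma$ be the supporting homomorphism of $\varphi$, and put $c=\varphi(1)$. For a simple summand of $E$ with matrix units $e_{pq}$, put $y=\varphi(e_{11})$. For $x\in\her((y-\delta)_+)\subseteq A_\infty$ define
\[
\hat x=\sum_p\sigma(e_{p1})x\sigma(e_{1p}),\qquad\Lambda(x)=\sigma(\psi(1))\hat x,
\]
and extend both maps to the direct sum of these hereditary subalgebras over the summands of $E$. The map $x\mapsto\hat x$ is a homomorphism commuting with $\sigma(E)$, so $\Lambda$ has order zero. Since $c\ge\delta$ on the support of $\hat x$, both $b\Lambda(x)$ and $\Lambda(x)b$ are within $\delta\|x\|$ of $\sigma(\psi(b))\hat x$ for $b\in\Omega$. Hence $\|[b,\Lambda(x)]\|\le2\delta\|x\|$. The map $z\mapsto\bigoplus(y-2\delta)_+z$ has order zero on $C$. Its composition with $\Lambda$ is $z\mapsto\sigma(\psi(1))(c-2\delta)_+z$, which is within $2\delta$ of $z\mapsto\varphi\psi(1)z$.

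Represent $y$ by positive elements $y_l\in A$ and put $H_l=\her((y_l-2\delta)_+)$. Then
\[
(y-2\delta)_+C\subseteq\textstyle\prod H_l/\bigoplus H_l\subseteq\her((y-\delta)_+).
\]
Each $H_l$ has approximations with $d+1$ colors whose downward maps are asymptotically order zero \cite[Proposition~3.2]{WZ}. Choose them sufficiently accurate for each $l$, and combine them with the maps above. We obtain $K$ pairs of order zero maps $C\to\mM_i\to A_\infty$ whose compositions sum to the inclusion within $(2n+3)\delta$. The image of the unit ball of each $\mM_i$ commutes with $\Omega$ within $2\delta$.

Let $(z_l)$, with $z_l\in H_l$, represent $(y-2\delta)_+t$. We claim that the supremum of $|\chi(z_l)|$ over the characters $\chi$ of $H_l$ tends to zero. A character of $H_l$ comes from an irreducible representation of $A$ in which $H_l$ acts by multiples of a rank one projection. If the claim failed, we would obtain $\pi_\omega$ such that $\pi_\omega((y-2\delta)_+)$ has rank one and the corresponding spatial character does not kill $t$. This proves the claim. A weak* limit of asymptotically order zero contractive positive functionals is a multiple of a character. So for sufficiently accurate approximations, the images of $z_l$ in the one-dimensional summands tend to zero uniformly.

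The maps $\mM_i\to A_\infty$ are induced by sequences of completely positive maps $E_l\to A$, and our assertions about them are limits of estimates that are uniform over the unit balls of the $E_l$. We may therefore let $\Omega$ increase and $\delta\to0$, and apply the $\eps$-test.
\end{proof}

\begin{corollary}\label{cor:RT}\leavevmode
\begin{enumerate}
\item If a positive contraction $t\in A_\infty\cap S'$ is killed by every spatial character, there are square-zero contractions $x_1,\dots,x_{3K}\in A_\infty\cap S'$ with $t\le\sum x_l^*x_l$.
\item Every commutative quotient of $A_\infty\cap S'$ has nuclear dimension less than $K$.
\item Let $D$ be unital and separable, and let $\theta\colon D\to A_\infty\cap S'$ have order zero. Suppose $p,q\in D_+$, that $q$ is full, and that $d_\tau(p)<d_\tau(q)$ for every tracial state $\tau$ on $D$. Then $\theta(p)\precsim\theta(q)^{\oplus K}$ in the sense of Cuntz, over $A_\infty\cap S'$.
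\end{enumerate}
\end{corollary}

\begin{proof}
Write $\mM_i=\mM_i^{1}\oplus\mM_i^{>1}$, separating the one-dimensional summands from the others. The unit of $\mM_i^{>1}$ is a sum of three elements $v^*v$ with $v^2=0$. For (1), take the elements $\varphi_i^{1/2}(v)$. For (2), lift a separable subalgebra of the quotient by the Choi--Effros theorem and apply the lemma. Order zero maps into commutative algebras vanish on $\mM_i^{>1}$, and $\mM_i^1$ has nuclear dimension zero.

For (3), it suffices to prove $\psi(p)\precsim\psi(q)$ for $\psi=\psi_i\theta$, since then
\[
\theta(p)\precsim\textstyle\bigoplus_i\varphi_i\psi_i\theta(p)\precsim\bigoplus_i\varphi_i\psi_i\theta(q)\precsim\theta(q)^{\oplus K}.
\]
Enumerate the simple summands, and represent $\psi(p)$ and $\psi(q)$ by positive matrices $p_m$ and $q_m$. If $\psi(p)\not\precsim\psi(q)$, there are $\eps>0$ and $\delta_m\to0$ with $\rank(p_m-\eps)_+>\rank(q_m-\delta_m)_+$ along a subsequence. Normalize the matrix traces by $\rank(p_m-\eps)_+$. The regularization of an ultralimit along the subsequence is a lower semicontinuous trace $\rho$ on $\mM_i$ with $d_\rho(\psi(q))\le1\le d_\rho(\psi(p))$. Then $\tau=\sup_r\rho\circ\psi^{1/r}$ is a lower semicontinuous trace on $D$ with $d_\tau(q)\le1\le d_\tau(p)$. It is nonzero, and it is bounded because $q$ is full. This contradicts the hypothesis.
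\end{proof}

\section{The elementary part of a crossed product}\label{sec:elementary}

In this section and the next, $A$ is unital and separable with $d=\dimnuc(A)<\infty$, the group $G$ is finite or $\Z$, and $B=A\rtimes_\alpha G$. We abbreviate $F=F(A)$ and note that $F^G\subseteq F(B)$. Let $\mS_k$ be the set of positive contractions in $F^G$ that are $k$-thin in $F(B)$. Put $J=\bigcap_{Y\in\mY}J_Y$.

\begin{proposition}\label{prop:cover}
There are $k$ and $s\in\mS_k$ with $1-s\in J$. If $G$ is finite, we may take $k=\dimel(A)+1$.
\end{proposition}

\subsection{Finite orbits}
Put $k_0=(\dimel(A)+1)(\hirsch(G)+1)$. We say that $s\in\mS_{k_0}$ \textbf{covers} a chart $Y$ if $s|_Y=1$.

\begin{lemma}\label{lem:basic}
Let $Y$ be a chart and $H\le G$ a subgroup of finite index. Suppose that $H$ fixes $Y$ pointwise and that $gY\cap Y=\emptyset$ for $g\notin H$. Then $Y$ can be covered.
\end{lemma}

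\begin{proof}
The subquotient $A(Y)=L/I$ is $H$-invariant, and $A(Y)\rtimes H$ is a $C(Y)$-algebra. Its fibers are AF if $H$ is finite, and are Morita equivalent to $C(\T)$ if $H\cong\Z$. By \eqref{eq:field}, its nuclear dimension is less than $k_0$.

Take quasicentral, asymptotically $H$-invariant approximate units $(u_n)$ of $L$ and $(v_m)$ of $I$. For each $n$, approximate the map $A\rtimes H\to A(Y)\rtimes H$, $b\mapsto u_n^{1/2}bu_n^{1/2}$, with $k_0$ colors, and lift the order zero maps to $L\rtimes H$. For large $m$, multiplication by $1-v_m$ nearly removes the errors in $I\rtimes H$ and keeps these maps nearly order zero. So if $m(n)$ grows fast, $z=(u_n(1-v_{m(n)}))\in F^H$ is $k_0$-colored in $F(A\rtimes H)$, and $z|_Y=1$.

By Lemma~\ref{lem:charts}(2), the ideals $J_{gY}$, $gH\in G/H$, are pairwise comaximal. Hence $F/\bigcap_gJ_{gY}$ contains the projection that is $1$ on $Y$ and $0$ on the other translates. Lemma~\ref{lem:charts}(3) lifts it to a positive contraction $w\in F^H$ with $w|_Y=1$ and $w\alpha_g(w)=0$ for $g\notin H$. Replace $w$ by a fast copy, and put $s=\sum_g\alpha_g(wz)\in F^G$, where $g$ runs over a transversal of $G/H$. Then $s|_Y=1$.

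Let $\lambda_g\in B$ be the canonical unitaries. The map $b\mapsto sb$ is the composition of the canonical embedding $B\to M_{G/H}(A\rtimes H)$, entrywise multiplication by $z$, and the map $e_{g,g'}\otimes x\mapsto\lambda_gwx\lambda_{g'}^*$. The last map has order zero on $M_{G/H}(A\rtimes H)$. For a sufficiently fast copy of $w$, its composition with each order zero map in the $n$th approximation for $z$ can therefore be corrected to an order zero map, with error at most $1/n$. So $s$ is $k_0$-colored, and Proposition~\ref{prop:thin} applies.
\end{proof}

\begin{lemma}\label{lem:sum}\leavevmode
\begin{enumerate}
\item Countably many charts that can be covered are covered by a single element of $\mS_{k_0}$.
\item If a chart $Y$ is a countable union of closed subsets that can be covered, then $Y$ can be covered.
\item A chart fixed pointwise by a normal subgroup of finite index can be covered.
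\end{enumerate}
\end{lemma}

\begin{proof}
For $s\in\mS_{k_0}$ and a fast diagonal $s'$ of elements of $\mS_{k_0}$, Lemma~\ref{lem:thin} shows that
\[
s\vee s':=s+(1-s)s'=1-(1-s)(1-s')
\]
lies in $\mS_{k_0}$. This covers finitely many charts at once, and a fast diagonal gives (1).

(2) Let $U$ be the union of the open subsets of $Y$ all of whose compact subsets can be covered. By (1), every compact subset of $U$ can be covered. Suppose $Z=Y\setminus U$ is nonempty. By Baire's theorem there is an open set $V$ such that $V\cap Z$ is nonempty and lies in one of the given closed subsets. Let $P\subseteq V$ be compact, and let $s$ cover $P\cap Z$. Write $s|_P=(f_n)$ with $0\le f_n\le1$, and choose $\eps_n\to0$ with $f_n>1-\eps_n$ on $P\cap Z$. The compact set $P_n=\{f_n\le1-\eps_n\}$ lies in $U$, so it is covered by some $s^{(n)}$. For a fast diagonal $s'$ of the $s^{(n)}$, the $n$th term of $s'|_P$ is at least $1-1/n$ on $P_n$. Hence $s\vee s'$ covers $P$. This shows $V\subseteq U$, a contradiction.

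(3) For $g\in G$, the set $Y\cap g^{-1}Y$ is locally closed in $Y$, and the $g$-fixed points form a closed subset of it because $Y$ is Hausdorff. Only finitely many sets arise in these ways. So $Y$ is a finite union of locally closed sets $Z$, each contained in or disjoint from each of them. The stabilizer $H$ is constant on $Z$. For $g\notin H$, either $gZ\cap Y=\emptyset$, or $g\colon Z\to Y$ is continuous without fixed points. Thus sufficiently small compact neighborhoods in $Z$ satisfy the hypotheses of Lemma~\ref{lem:basic}. Now apply (2).
\end{proof}

Parts (1) and (3) prove Proposition~\ref{prop:cover} for finite $G$.

\subsection{Infinite orbits}
We need a variant of van Douwen's coloring theorem \cite{vD}.

\begin{lemma}\label{lem:color}
Let $X$ be compact Hausdorff with $\dim X\le n$, let $X_0\subseteq X$ be closed, and let $\beta\colon X_0\to X$ be continuous and injective. Let $P\subseteq X$ be a closed set containing no fixed point of $\beta$. There are $f_1,\dots,f_{2n+3}\in C(X,[0,1])$ with $\max_cf_c=1$ on $P$ and $f_c\cdot(f_c\circ\beta)=0$ on $X_0$.
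\end{lemma}

\begin{proof}
Call $x$ and $\beta(x)$ neighbors, and call a set independent if it contains no pair of neighbors. By compactness, a closed independent set has an independent open neighborhood. It therefore suffices to cover $P$ by $2n+3$ closed independent sets.

The set $P$ is a finite union of closed independent sets, which we add one at a time. Suppose closed independent sets $Z_1,\dots,Z_{2n+3}$ cover the part treated so far. Enlarging them to open sets and shrinking again, we may assume that no point lies in more than $n+1$ of them. Let $P'$ be the next set. Each point has at most two neighbors, so the open sets $O_c$ of points with no neighbor in $Z_c$ cover $P'$. Write $P'=\bigcup P'_c$ with $P_c'\subseteq O_c$ closed, and replace $Z_c$ by $Z_c\cup P'_c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover} for $G=\Z$]
For $Y\in\mY$ and $g\ne0$, the $g$-fixed points of $Y$ form a locally compact, $\sigma$-compact set. By Lemma~\ref{lem:sum}, some $s_0\in\mS_{k_0}$ covers every compact subset of each of these sets. Write $F/J=C(X)$, and let $X_Y\subseteq X$ be the spectrum of $F/J_Y$. By Corollary~\ref{cor:RT}(2), $C(X)$ has nuclear dimension at most $d'=(d+1)^2-1$, so $\dim X\le d'$.

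\emph{Claim: if $\chi\in X_Y$ is fixed by some $g\ne0$, then $\chi(s_0)=1$.}
Suppose $\chi(s_0)<1-\eps$. Let $P_n\subseteq Y$ be the set where the $n$th term of $s_0|_Y$ is at most $1-\eps$. Let $(Z_m)$ be an increasing sequence of compact subsets of $Y\cap g^{-1}Y$ that eventually contains every compact subset. If $m(n)\to\infty$ slowly, then $g$ has no fixed point in $P_n\cap Z_{m(n)}$ for large $n$. Apply Lemma~\ref{lem:color} to $g\colon Z_{m(n)}\to Y$ and $P_n$, and lift the resulting sequences to positive contractions $f_1,\dots,f_{2d+3}\in F$ by Lemma~\ref{lem:charts}(1). Then $(1-\eps-s_0)_+\prod_c(1-f_c)\in J_Y$, so $\chi(f_c)=1$ for some $c$. On the other hand, $f_c\,\alpha_g^{-1}(f_c)$ restricts to zero on every $Z_m$. By Lemma~\ref{lem:charts}(2) it lies in $J_Y+J_{g^{-1}Y}$, on which $\chi$ vanishes. This is a contradiction.

Fix $g\ne0$ and $\eps>0$. By the claim and Lemma~\ref{lem:color}, now applied to $X$, there are positive contractions $f_1,\dots,f_{2d'+3}\in F$ with
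\begin{equation}\label{eq:free}
f_c\,\alpha_g(f_c)\in J_Y,\qquad(1-\eps-s_0)_+\prod_c(1-f_c)\in J_Y
\end{equation}
for all $Y$ in any given finite subset of $\mY$. By the $\eps$-test, we can achieve \eqref{eq:free} for all $Y\in\mY$ at once. Do this for every $g\ne0$ and every rational $\eps>0$. Choose a separable, unital, invariant subalgebra $C(X')\subseteq C(X)$ with $\dim X'\le d'$ that contains the images of $s_0$ and of all these elements; see \cite[Proposition~2.6]{WZ}. By \eqref{eq:free}, $\Z$ acts freely on the invariant open set $U=\{s_0<1\}\subseteq X'$.

Lemma~\ref{lem:charts}(3) gives an equivariant order zero map $C(X')\to F$ sending $1-s_0$ to $(1-e)(1-s_0)$, where $e\in J$ commutes with $s_0$. It induces an order zero map $(A\otimes C_0(U))\rtimes\Z\to B_\infty$. The map $b\mapsto(1-e)(1-s_0)b$ on $B$ factors through it. By Theorem~\ref{thm:quoted}(3), $(1-e)(1-s_0)$ is $k_1$-colored for some finite $k_1$. Then $s=s_0+(1-e)(1-s_0)$ lies in $\mS_{k_0+k_1}$, and $1-s\in J$.
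\end{proof}

\subsection{Removing the characters}
From now on fix $k$ as in Proposition~\ref{prop:cover}. For a positive contraction $T\in F^G$, define the unital $G$-algebra
\[
\mE_T=(F\cap\{T\}')\big/\{x\in F\cap\{T\}':xT=0\}.
\]
Here $F\cap\{T\}'=A_\infty\cap S'$ for $S=C^*(A,T)$. This is a quotient of $A\otimes C([0,1])$, so Section~\ref{sec:commutants} applies with $K=2(d+1)^2$.

\begin{proposition}\label{prop:nochar}
There is $T$ with $1-T\in\mS_k$ such that $\mE_T$ contains finitely many square-zero elements $x_l$ with $\sum x_l^*x_l\ge1$.
\end{proposition}

\begin{proof}
Every spatial character $\chi$ of $F$ vanishes on $J$. Indeed, let $y\in A$ be a positive contraction such that $\pi_\omega(y)$ is the projection onto the vector $\xi$ defining $\chi$. Take $a$ close to $y$ in the dense set of Section~\ref{sec:charts}. Then $\omega$-most of the representations lie in $Y_a$, and $\pi_\omega(f_0(a))\xi\ne0$. For $x\in J$ we have $\pi_\omega(f_0(a)x)=0$, so $\chi(x)=0$.

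Let $s$ be as in Proposition~\ref{prop:cover}. Corollary~\ref{cor:RT}(1) gives finitely many square-zero contractions $y_l\in F$ with $1-s\le\sum y_l^*y_l$. They need not commute with $s$. For each $m$, take $m^2$ successively faster, mutually commuting copies $(s^{(i)},y^{(i)}_l)$ of these elements, and put
\[
T_m=\prod_{i=1}^{m^2}\Bigl(1-\frac{s^{(i)}}m\Bigr),\qquad\bar s_m=\frac1{m^2}\sum_{i=1}^{m^2}s^{(i)}.
\]
Then $1-T_m\in\mS_k$ by Lemma~\ref{lem:thin}(2), and $\|[T_m,y_l^{(i)}]\|\le2/m$. Since $T_m\le\exp(-m\bar s_m)$, we also have $\|T_m\bar s_m\|\le1/m$.

Let $T$ and $\bar s$ be diagonals along a common fast function $r$. Then $1-T\in\mS_k$ and $T\bar s=0$. Only finitely many copies occur for each $m$. So we may also arrange that, for every choice of indices $i(m)\le m^2$, the diagonals $s'$ and $y'_l$ of $s^{(i(m))}$ and $y_l^{(i(m))}$ along $r$ lie in $F\cap\{T\}'$ and satisfy
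\begin{equation}\label{eq:witness}
(y_l')^2=0,\qquad1-s'\le\sum_l(y_l')^*y_l'.
\end{equation}

Let $\chi$ be a spatial character of $F\cap\{T\}'$, given by representations $\pi_m$ and a vector $\xi=(\xi_m)$. If $\chi(T)\ne0$, then $\langle\pi_\omega(\bar s)\xi,\xi\rangle=0$. Choose $i(m)$ so that the $r(m)$th term of $s^{(i(m))}$ has the least value in the vector state of $\xi_m$. Then $\chi(s')=0$, which contradicts \eqref{eq:witness}. Hence every spatial character kills $T$, and therefore kills each $T^{1/j}$. By Corollary~\ref{cor:RT}(1) and the $\eps$-test, there are square-zero contractions $x_1,\dots,x_{3K}\in F\cap\{T\}'$ with $T^{1/j}\le\sum x_l^*x_l$ for all $j$. Their images in $\mE_T$ are as required.
\end{proof}

\section{A useful class of actions}\label{sec:admissible}

\begin{definition}
A unital separable $G$-algebra $D$ is \textbf{admissible} if there is a unital equivariant homomorphism $D\to\mE_T$ for some $T$ with $1-T\in\mS_k$.
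\end{definition}

\begin{proposition}\label{prop:Z}
The Jiang--Su algebra, with the trivial action, is admissible.
\end{proposition}

If $1\in\mS_k$ this holds with $T=0$, so we assume $1\notin\mS_k$.

\begin{lemma}\label{lem:admissible}\leavevmode
\begin{enumerate}
\item If $D$ and $D'$ are admissible, then so is $D\otimes D'$.
\item If each $D_m$ is admissible, then so is every unital, separable, invariant subalgebra of $\prod D_m/\bigoplus D_m$.
\end{enumerate}
In particular, infinite tensor powers of admissible algebras are admissible.
\end{lemma}

\begin{proof}
(1) Lift the images of $D\to\mE_T$ and $D'\to\mE_{T'}$ to separable invariant subalgebras of $F$ containing $T$ and $T'$ respectively. Replace the second by a fast copy, so that it commutes with the first. We obtain commuting homomorphisms into $\mE_{TT'}$, and $1-TT'=(1-T)+T(1-T')$ lies in $\mS_k$ by Lemma~\ref{lem:thin}(2).

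(2) Fix homomorphisms $D_m\to\mE_{T_m}$, and a countable, dense, invariant, unital $*$-subalgebra over $\Q[i]$ of the given algebra. Represent each of its elements $x$ by a sequence $(x_m)$ bounded by $\|x\|$, and lift the image of $x_m$ to $F\cap\{T_m\}'$ with the same bound. Take diagonals $\tilde x$ of these lifts and $T$ of the $T_m$ along a common fast function. Then $1-T\in\mS_k$ and $\tilde x\in F\cap\{T\}'$. Every algebraic relation among the elements $x$ and their translates holds among the $\tilde x$ after multiplication by $T$. So $x\mapsto\tilde x$ extends to the required homomorphism.
\end{proof}

By (2), a finite system of relations on contractions, possibly involving the action, has an exact solution in an admissible algebra as soon as it has arbitrarily accurate solutions in admissible algebras. By Theorem~\ref{thm:quoted}(2), to prove Proposition~\ref{prop:Z} it suffices to find \emph{an admissible algebra whose fixed point algebra has no characters}.

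Proposition~\ref{prop:nochar} gives an admissible algebra $D_0$ without characters. Put $D=D_0^{\otimes\infty}$. It is admissible and $\mZ$-stable, and we identify it equivariantly with each of its tensor powers.

\subsection{Finite groups}

\begin{proof}[Proof of Proposition~\ref{prop:Z} for finite $G$]
Suppose $\chi$ is a character of $(D^{\otimes\infty})^G$, and extend it to a state on $D^{\otimes\infty}$. Put $n=|G|$, and let $V\subseteq D^{\otimes n}$ consist of the elements fixed by $G$ and by all permutations of the factors. For $z\in V$ and an $n$-element set $I$ of tensor factors, write $z^I$ for the copy of $z$ on $I$. By Ramsey's theorem and separability, we may pass to an infinite set of factors so that $\chi(z^I)$ converges as $\min I\to\infty$, for every $z\in V$.

Average the state over the permutations of the first $m$ factors and take a weak* limit point. This is a symmetric state $\rho$ with $\rho(z^*z)=|\rho(z)|^2$ for $z\in V$. By St{\o}rmer's de Finetti theorem \cite{St}, whose proof does not depend on the tensor norm, $\rho$ is a barycenter of product states $\rho_0^{\otimes\infty}$. Hence there is a state $\rho_0$ on $D$, with GNS vector $\xi$, such that $z\xi^{\otimes n}\in\C\xi^{\otimes n}$ for all $z\in V$.

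Let $x\in D$. After adding a scalar, we may assume that all the vectors $\alpha_g(x)\xi$ are nonzero. The symmetrization of $\bigotimes_{g\in G}\alpha_g(x)$ lies in $V$, so the symmetric product of these vectors is a multiple of $\xi^{\otimes n}$. By unique factorization in the symmetric algebra, $x\xi\in\C\xi$. Thus $\rho_0$ is a character of $D$, which is impossible.
\end{proof}

\subsection{Almost invariant matrix units}
For the rest of the section $G=\Z$, and $\alpha$ denotes the generating automorphism. The use of quadratic expressions with Gaussian limits in the next proof is adapted from the work on equivariant property $\Gamma$ for simple algebras in \cite{OA3,Gar}.

\begin{lemma}\label{lem:tracial}
For $N\ge1$ and $\delta>0$ there is an order zero map $\Theta\colon M_N\to D$ with $\|\alpha\Theta-\Theta\|<\delta$ and $\tau(1-\Theta(1))<\delta$ for every tracial state $\tau$.
\end{lemma}

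\begin{proof}
We may assume that $D$ has tracial states. For an order zero map $\varphi\colon M_N\to D$, put
\[
\Delta(\varphi)=1-\varphi(1)+\sum_{i,j}|\alpha\varphi(e_{ij})-\varphi(e_{ij})|^2.
\]

\emph{Step 1. For every $\kappa>0$ there are $\varphi_1,\dots,\varphi_m$ with $\frac1m\sum_j\tau(\Delta(\varphi_j))<\kappa$ for all $\tau$.}
If $\tau$ is invariant, Theorem~\ref{thm:quoted}(4) applies to $\pi_\tau(D)''$ and gives almost invariant unital copies of $M_N$ in it. By Kaplansky's theorem and projectivity, there is $\varphi$ with $\tau(\Delta(\varphi))<\kappa$. By the minimax theorem, some average of finitely many elements $\Delta(\varphi)$, with repetitions allowed, has trace less than $\kappa$ for all invariant $\tau$. Averaging also over the translates $\alpha^l\varphi$ in a long interval gives the bound for all $\tau$.

\emph{Step 2. For every $m$ and $\eta>0$ there are orthogonal positive contractions $f_1,\dots,f_m\in D$ with $|\tau(f_j)-1/m|\le\eta$ and $\|\alpha(f_j)-f_j\|_{2,\tau}\le\eta$ for all $\tau$.}
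Apply Step~1 with $N=2$ and a small $\kappa'$, obtaining $l$ maps, and put $x_j=\varphi_j(e_{11}-e_{22})$. For every $\tau$ we have $\tau(x_j)=0$, and the averages over $j$ of $\tau(1-x_j^2)$ and of $\|\alpha(x_j)-x_j\|_{2,\tau}^2$ are at most $2\kappa'$. With superscripts indicating tensor factors, let
\[
Q=\frac1l\sum_{a,b=1}^lx_b^{(a)}x_a^{(l+b)}\in D^{\otimes2l}.
\]
An extreme tracial state $\tau$ on a tensor product is a product trace. It vanishes on any product of summands of $Q$ or $\alpha(Q)$ in which some tensor factor is used exactly once. Each $x_j$ occurs exactly once in each tensor factor of $Q$. Therefore
\[
\tau(Q)=0,\qquad1-4\kappa'\le\tau(Q^2)\le1,\qquad\|\alpha(Q)-Q\|_{2,\tau}^2\le8\kappa',\qquad\tau(Q^4)\le\frac{(3l^2)^2}{l^4}=9.
\]
Let $Q'$ be $n^{-1/2}$ times the sum of $n$ copies of $Q$ in separate tensor factors. Then $\|\alpha(Q')-Q'\|^2_{2,\tau}\le8\kappa'$. By the Berry--Esseen theorem, the distribution of $Q'$ tends to the standard Gaussian as $n\to\infty$ and $\kappa'\to0$, uniformly over product traces. Take $f_j=g_j(Q')$, where the $g_j\colon\mathbb R\to[0,1]$ are disjointly supported Lipschitz functions with Gaussian integrals close to $1/m$, chosen in advance. The invariance estimate follows because Lipschitz functions are Lipschitz in the $2$-norm.

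\emph{Step 3.} With $\varphi_j$ from Step~1 and $f_j$ from Step~2, the map $\sum_j\varphi_j\otimes f_j$ has order zero. For $\eta$ small enough, $\Delta$ of this map has trace at most $3\kappa$ on every product trace, hence on every tracial state. Letting $\kappa\to0$, we obtain an order zero map $\Theta'\colon M_N\to D_\infty$ that is unital and invariant modulo the ideal
\[
\mathcal J=\{(x_n):\textstyle\sup_\tau\tau(x_n^*x_n)\to0\}.
\]
As in Lemma~\ref{lem:charts}(3), there is an invariant positive contraction $e\in\mathcal J$ that commutes with the image of $\Theta'$ and acts as a unit on the image of $\alpha\Theta'-\Theta'$. Then $(1-e)\Theta'$ is invariant, has order zero, and is unital modulo $\mathcal J$. Lift it to a sequence of order zero maps and take a late term.
\end{proof}

We next recall some facts about the Arveson spectrum. For $f\in\ell^1(\Z)$, the element $\alpha_f(x)=\sum_nf(n)\alpha^n(x)$ has spectrum in the support of $\hat f$. The spectrum of a product lies in the product of the spectra. Call $x$ \textbf{$\delta$-slow} if its spectrum lies in $\{e^{it}:|t|\le\delta\}$. In that case
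\begin{equation}\label{eq:slow}
\|\alpha(x)-x\|\le c_0\delta\|x\|,\qquad\rho(|\alpha(x)-x|^2)\le\delta^2\rho(|x|^2)
\end{equation}
for an absolute constant $c_0$ and every invariant state $\rho$. The first estimate is Bernstein's inequality, and the second is the spectral theorem in the GNS space.

\begin{lemma}\label{lem:word}
For $\delta>0$ there are $n\ge1$ and a finite set $\mathcal P\subseteq\ell^1(\Z)$ with $\sum_{f\in\mathcal P}\alpha_f=\mathrm{id}$ and the following property. For all $f_1,\dots,f_n\in\mathcal P$ there is a nonempty set $I\subseteq\{1,\dots,n\}$ such that every product $\prod_{i\in I}\alpha_{f_i}(x_i)$ is $\delta$-slow.
\end{lemma}

\begin{proof}
Take $n\ge4\pi/\delta$, and let the $\hat f$ form a smooth partition of unity on $\T$, with each $\hat f$ supported in an arc of radius $\delta/2n$ about a point $z_f$. Two of the $n+1$ partial products of $z_{f_1},\dots,z_{f_n}$ are within $\delta/2$ of each other. Let $I$ be the interval between them.
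\end{proof}

Call a positive contraction \textbf{saturated} if it has norm one in every nonzero quotient. An irreducible representation $\pi$ of a tensor product restricts to commuting factor representations $\pi_i$. Hence the image of each $\pi_i$ is prime, and the image of $\pi$ maps onto the minimal tensor product of these images. In particular, tensor products of saturated elements are saturated.

\begin{lemma}\label{lem:saturated}
For every power $N$ of $2$ and every $\delta>0$ there is an order zero map $\Theta\colon M_N\to D$ with $\|\alpha\Theta-\Theta\|<\delta$ and $\Theta(1)$ saturated.
\end{lemma}

\begin{proof}
\emph{Step 1. There are orthogonal saturated elements $a,b\in D$ that are as nearly invariant as we wish.}
Take $q\in\mZ\subseteq D$ with spectrum $[0,1]$, and for $\eta>0$ put
\[
z=\sum_{j\in\Z}e^{-\eta|j|}\alpha^j(q^{\otimes m})\in D^{\otimes m}.
\]
Choose $W$ with $\sum_{|j|>W}e^{-\eta|j|}<1/20$. Every nonzero quotient of $D$ has, for each $j$, a state vanishing on $\alpha^j(q)$. It therefore has a state that is at most $1-1/(2W+1)$ on all $\alpha^j(q)$ with $|j|\le W$. Taking products of such states, we see that for large $m$ the spectrum of $z$ meets $[0,1/10]$ in every nonzero quotient. It also meets $[1,\infty)$, since $z\ge q^{\otimes m}$. As $e^{-\eta}z\le\alpha(z)\le e^\eta z$, operator monotonicity shows that $v=z(1+z)^{-1}$ satisfies $\|\alpha(v)-v\|\le e^\eta-1$. Apply to $v$ two fixed functions with disjoint supports, equal to $1$ on $[0,1/10]$ and on $[1/2,1]$ respectively.

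\emph{Step 2. For every irreducible representation $\pi$ of $D$ and every $\eta>0$ there is a square-zero contraction $y\in D$ with $\|\pi(y)\|>1/2$ and $\|\alpha(y)-y\|<3c_0\eta$.}
Take $n$ and $\mathcal P$ from Lemma~\ref{lem:word} for $\eta$, and identify $D$ with $D^{\otimes n}$. Step~1 gives invariant orthogonal elements $a,b\in D_\infty$, represented by sequences of saturated elements. By primeness, in the sequence algebra of the $i$th tensor factor there is an element $x_i=bz_ia$ all of whose terms have norm at least $1/2$ under $\pi$. Then $\pi_\infty(x_1\cdots x_n)\ne0$, where $\pi_\infty$ denotes termwise application of $\pi$. So some product $\alpha_{f_1}(x_1)\cdots\alpha_{f_n}(x_n)$ is not killed by $\pi_\infty$. Its factors commute and have square zero. Lemma~\ref{lem:word} now gives an $\eta$-slow, square-zero subproduct that is not killed by $\pi_\infty$.

Let $I=\bigcap_j\ker(\pi\alpha^j)$. Normalize the image of this subproduct in $(D/I)_\infty$ and represent it by square-zero contractions. By \eqref{eq:slow}, some term has norm greater than $3/4$ and is moved by less than $2c_0\eta$. After a translation, its image under $\pi$ has norm greater than $3/4$. Lift this term to $D$, multiply by $1-e$ for $e$ far out in a quasicentral, asymptotically invariant approximate unit of $I$, and correct the result to a square-zero contraction.

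\emph{Step 3.} By compactness of $\Prim(D)$, finitely many elements $y_1,\dots,y_m$ from Step~2 serve for all $\pi$. Using Step~1, the elements $e_j=b^{\otimes(j-1)}\otimes a\otimes1^{\otimes(m-j)}$ are orthogonal, saturated, and as nearly invariant as we wish. Then $\sum_jy_j\otimes e_j$ is a square-zero contraction that is moved by less than $4c_0\eta$ and has norm greater than $1/2$ in every irreducible representation. Applying the function $\min(2t,1)$ to the associated order zero map proves the case $N=2$. Tensor powers give the general case.
\end{proof}

We use a standard device for joining order zero maps $\varphi,\psi\colon M_N\to D$ with commuting ranges; compare \cite{W10}. The universal algebra for such a pair consists of the continuous functions $f\colon[0,1]^2\to M_N\otimes M_N$ with $f(s,0)\in M_N\otimes1$, $f(0,t)\in1\otimes M_N$ and $f(0,0)=0$. Let $(U_r)_{r\in[0,1]}$ be a path of unitaries from $1$ to the flip. The formula
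\[
x\longmapsto(s+t-st)\,U_{t/(s+t)}(x\otimes1)U_{t/(s+t)}^*
\]
defines an order zero map $\varphi\vee\psi$ with
\[
1-(\varphi\vee\psi)(1)=(1-\varphi(1))(1-\psi(1)).
\]
The construction is natural and continuous in $(\varphi,\psi)$, so it preserves invariance and approximate invariance.

\begin{lemma}\label{lem:defect}
Let $K=2(d+1)^2$. For every power $N$ of $2$ there are an admissible algebra $D_N$, an invariant order zero map $\Theta\colon M_N\to D_N$, and elements $v_1,\dots,v_K\in D_N$ with
\[
\sum_{l=1}^Kv_l^*v_l=1-\Theta(1),\qquad\Theta(e_{11})v_l=v_l.
\]
\end{lemma}

\begin{proof}
Join the maps of Lemmas~\ref{lem:tracial} and~\ref{lem:saturated}, placed in different tensor factors. This gives an almost invariant order zero map $\Theta_0\colon M_N\to D$ such that $\Theta_0(1)$ is saturated and $\tau(1-\Theta_0(1))<\delta$ for all $\tau$. Put
\[
\Theta=\min(2\Theta_0,1),\qquad p=1-\Theta(1),\qquad q=(\Theta_0(e_{11})-\tfrac12)_+.
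\]
Then $q$ is full and $\Theta(e_{11})q=q$. For small $\delta$ we have $d_\tau(p)\le2\delta<(1-2\delta)/N\le d_\tau(q)$.

Fix a homomorphism $D\to\mE_T$ witnessing admissibility, and let $\tilde x$ denote a lift of the image of $x$, positive when $x$ is. The map $x\mapsto T\tilde x$ has order zero, so Corollary~\ref{cor:RT}(3) gives $T\tilde p\precsim(T\tilde q)^{\oplus K}$ over $F\cap\{T\}'$. Hence each $T^{1/j}\tilde p$ is a limit of sums $\sum_{l=1}^Kv_l^*v_l$ with $v_l$ in the closed right ideal generated by $T\tilde q$. A lift of $\Theta(e_{11})$ acts as a left unit on this right ideal. Letting $j\to\infty$ and using the $\eps$-test, we obtain $v_l\in\mE_T$ satisfying both relations.

The invariant subalgebra of $\mE_T$ generated by the $v_l$ and the image of $D$ is admissible. In it, $\Theta$ is as nearly invariant as we wish. Now apply Lemma~\ref{lem:admissible}(2).
\end{proof}

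\subsection{Absorbing the defect}
The elements $v_l$ in Lemma~\ref{lem:defect} need not be invariant. What matters is that their number does not depend on $N$.

\begin{proof}[Proof of Proposition~\ref{prop:Z} for $G=\Z$]
We first work in $\tilde D=\prod_ND_N$. Let $v_l\in\tilde D$ be the elements given by Lemma~\ref{lem:defect}, and put $p=\sum_lv_l^*v_l$. This is an invariant positive contraction.

Fix $\delta>0$ and take $n$ and $\mathcal P$ from Lemma~\ref{lem:word}. List the elements $\alpha_f(v_l)$, $f\in\mathcal P$, as $x_1,\dots,x_m$. By the Cauchy--Schwarz inequality, each $x_i^*x_i$ is dominated by a multiple of $p$, and $p$ is dominated by a multiple of $\sum_ix_i^*x_i$. For a word $w\in\{1,\dots,m\}^n$, let $I(w)$ be the set given by Lemma~\ref{lem:word}. Let $y_w\in\tilde D^{\otimes n}$ be the elementary tensor whose $i$th factor is $x_{w_i}$ for $i\in I(w)$ and $p^{1/2}$ otherwise. Then $y_w$ is $\delta$-slow. Writing $\mathbf p=p^{\otimes n}$, we have $c^{-1}\mathbf p\le\sum_wy_w^*y_w\le c\,\mathbf p$ for some $c\ge1$. Put
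\[
P=\frac1W\sum_{r=1}^W\sum_w\alpha^r(|y_w|^2),\qquad P'=\frac1W\sum_{r=1}^W\sum_w\alpha^r(|\alpha(y_w)-y_w|^2),\qquad R=(P+c^{-1})^{-1/2}.
\]
For large $W$ we have
\begin{equation}\label{eq:P}
c^{-1}\mathbf p\le P\le c\,\mathbf p,\qquad P'\le\delta^2(P+c^{-1}),\qquad\|\alpha(R)-R\|\le\delta c^{-1/2}.
\end{equation}
The first assertion holds because $\mathbf p$ is invariant. If the second failed for arbitrarily large $W$, a limit of averaged states would be an invariant state violating \eqref{eq:slow}. The third follows from $\|\alpha(P)-P\|\le2c/W$.

Now choose $N\ge2Wm^n$ and pass to the admissible quotient $D_N^{\otimes n}$. Assign distinct indices $j(w,r)\le N$ to the pairs $(w,r)$, let $i(w)=\min I(w)$, and put
\[
Y=W^{-1/2}\sum_{r=1}^W\sum_w\Theta(e_{j(w,r),1})^{(i(w))}\,\alpha^r(y_w).
\]
Every translate of $y_w$ is fixed on the left by $\Theta(e_{11})^{(i(w))}$, and so is killed on the left by $p^{(i(w))}$. It is also left divisible by $(p^{1/2})^{(i)}$ for each $i<i(w)$. Since $p$ commutes with the image of $\Theta$, summands with different values of $i(w)$ have orthogonal ranges. Summands with the same value have orthogonal ranges because their indices $j(w,r)$ differ. The same reasoning applies to the summands of $\alpha(Y)-Y$, as $\Theta$ is invariant. Therefore
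\[
Y^*Y=P,\qquad|\alpha(Y)-Y|^2=P',\qquad\mathbf pY=0.
\]

Let $X=YR$, a contraction. Since $X^*X\le c^2\mathbf p$ and $\mathbf pY=0$, we have $X^2=0$. By \eqref{eq:P} and operator monotonicity,
\[
\|\alpha(X)-X\|\le2\delta,\qquad X^*X=P(P+c^{-1})^{-1}\ge\mathbf p(\mathbf p+1)^{-1}\ge\tfrac12\mathbf p.
\]
The join of the $n$ copies of $\Theta$ is an invariant order zero map taking $1$ to $1-\mathbf p$. As $N$ is even, it gives an invariant square-zero contraction $X'$ with $X'^*X'+X'X'^*=1-\mathbf p$. Thus
\[
X^*X+X'^*X'+X'X'^*\ge\tfrac12.
\]
Let $\delta\to0$ and apply Lemma~\ref{lem:admissible}(2). We obtain an admissible algebra containing invariant square-zero elements that satisfy this inequality. Its fixed point algebra has no characters.
\end{proof}

\section{Nuclear dimension bounds}\label{sec:bounds}

\subsection{Finite groups and the integers}

\begin{theorem}\label{thm:main}
Let $A$ be a separable C*-algebra of finite nuclear dimension.
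\begin{enumerate}
\item We have $\dimnuc(A)\le2\dimel(A)+3$.
\item Every crossed product of $A$ by a finite group or by $\Z$ has finite nuclear dimension.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume that $A$ is unital. Let $G$ be finite or $\Z$, and put $B=A\rtimes G$. Proposition~\ref{prop:Z} gives $T$ with $1-T\in\mS_k$ and a unital homomorphism from $\mZ$ to the fixed points of $\mE_T$. Multiplying lifts by $T$ gives an order zero map $\mZ\to F(A)^G\subseteq F(B)$. This induces an order zero map $B\otimes\mZ\to B_\infty$ with $b\otimes1\mapsto Tb$. By Theorem~\ref{thm:quoted}(1), $T$ is $2$-colored. By Lemma~\ref{lem:thin}(1), $1-T$ is $2k$-colored. Hence $\dimnuc(B)\le2k+1$, which proves (2). For trivial $G$ we have $k=\dimel(A)+1$, which proves (1).
\end{proof}

\subsection{Groups of finite Hirsch length}

\begin{lemma}\label{lem:dimel}
Let $A$ be a separable C*-algebra.
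\begin{enumerate}
\item If $A$ is the closure of an increasing union of subalgebras $A_i$, then $\dimel(A)\le\sup_i\dimel(A_i)$.
\item If $G$ is finite or $\Z$, then $\dimel(A\rtimes G)\le\dimel(A)+\hirsch(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let a chart $Y$ be given by $p\in A/I$. After a unitary conjugation, $p$ lies in the image of some $A_i$. Then $C(Y)$ is the inductive limit of the commutative algebras $p(A_j/(A_j\cap I))p$, whose spectra are charts of the $A_j$.

(2) We may assume that $A$ is unital. Let $\pi$ be an irreducible representation of $A\rtimes G$ whose image contains the compact operators, and put $\bar A=\pi(A)$. We first show that $\bar A$ has a nonzero elementary ideal.

For finite $G$, the incomparability theorem of Lorenz and Passman \cite{LP} says that an ideal properly containing a prime ideal of $A\rtimes G$ has strictly larger intersection with $A$. So $\bar A$ contains a nonzero compact operator, as required.

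For $G=\Z$, let $P$ be the kernel of $\pi$ in $\bar A\rtimes\Z$. Its orbit under the dual action of $\T$ is dense, since $\pi$ is faithful on $\bar A$. The set $Z=\overline{\{P\}}\setminus\{P\}$ is closed. By compactness of $\T$, the set $\T Z$ is closed and $\Prim(\bar A\rtimes\Z)=\T P\cup\T Z$. This union is disjoint, because $\{z\in\T:zP\supseteq P\}$ is a closed subsemigroup of $\T$, hence a subgroup $\Gamma$. Thus $\T P$ is open, and it is homeomorphic to $\T/\Gamma$ because $P$ is closed in it. It corresponds to an ideal $L\rtimes\Z$ with $L$ a nonzero ideal of $\bar A$. By Takai duality and Green's imprimitivity theorem \cite{Green}, $L$ is Morita equivalent to the crossed product of an elementary algebra by the compact group $\Gamma$. So $L$ is a direct sum of elementary algebras.

Let $\sigma$ be the open point of $\Prim(\bar A)$ given by an elementary ideal, and let $H$ be its stabilizer. Choose $Y\in\mY$ containing $\sigma$. From a countable base of $\Prim(A)$, choose an open set $O$ such that $O\cap\Prim(\bar A)=\{\sigma\}$ and $Y\cap O$ is closed in $O$. Then $\sigma$ lies in
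\[
\{\rho\in Y\cap O:h\rho=\rho\text{ for }h\in H,\ g\rho\notin O\text{ for }g\notin H\}.
\]
There are countably many sets of this form. Each is locally closed in a chart, so it is a countable union of charts $Y'$. We have $GY'\cap O=Y'$. Hence $GY'$ is locally closed and is the topological disjoint union of the translates $gY'$, $gH\in G/H$. The crossed product of the corresponding subquotient of $A$ is Morita equivalent to $A(Y')\rtimes H$, and its spectrum contains $\pi$ when $\sigma\in Y'$.

If $H$ is finite, then $\dimel(A(Y')\rtimes H)\le\dim Y'$ by \eqref{eq:field}. If $H\cong\Z$, then every chart of $A(Y')\rtimes H$ maps continuously to $Y'$ with fibers contained in circles, so it has dimension at most $\dim Y'+1$ by the Hurewicz theorem. Every chart of $A\rtimes G$ is covered by the spectra of these countably many subquotients. The countable sum theorem completes the proof.
\end{proof}

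\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:B}]
Let $\mathcal G$ be the class of countable elementary amenable groups $G$ of finite Hirsch length with the following property. For every twisted action of $G$ on a separable algebra $A$ of finite nuclear dimension, the twisted crossed product has finite nuclear dimension and has elementary dimension at most $\dimel(A)+\hirsch(G)$. By Theorem~\ref{thm:main}(1), the groups in $\mathcal G$ satisfy Theorem~\ref{thm:A}.

Finite groups and $\Z$ lie in $\mathcal G$, by the Packer--Raeburn stabilization trick \cite{PR}, Theorem~\ref{thm:main}(2) and Lemma~\ref{lem:dimel}(2). The class $\mathcal G$ is closed under extensions, since a twisted crossed product by an extension is an iterated twisted crossed product \cite{PR}. Suppose that $G$ has finite Hirsch length and is an increasing union of groups $G_i\in\mathcal G$. The crossed products by the $G_i$ have nuclear dimension at most $2(\dimel(A)+\hirsch(G))+3$, and so does their inductive limit. With Lemma~\ref{lem:dimel}(1), this gives $G\in\mathcal G$.

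In particular, $\mathcal G$ contains the countable locally finite groups and the countable nilpotent groups of finite Hirsch length. By the structure theorem in Section~\ref{sec:hirsch}, it contains every countable elementary amenable group of finite Hirsch length. This proves Theorem~\ref{thm:A}. For countable groups, Theorem~\ref{thm:B} is the case $A=\C$, and the general case follows by an inductive limit.
\end{proof}

\section{Groups of infinite Hirsch length}\label{sec:infinite}

The counterexample combines McLain's group \cite{McL} with the embedding method of B.~H.~Neumann, H.~Neumann and P.~Hall \cite{NN,Hall}.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Consider matrices with rows and columns indexed by the ordered set $\Q$. Let $M$ be the group generated by the matrices $1+qe_{xy}$ with $x<y$ and $q\in\Q$. It is a directed union of unitriangular groups $UT_n(\Q)$. It is perfect, because
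\begin{equation}\label{eq:perfect}
[1+qe_{xz},1+e_{zy}]=1+qe_{xy}\qquad(x<z<y).
\end{equation}
Let $L$ be generated by $M$ and the diagonal matrices $d_x=1-2e_{xx}$. Then $[L,L]=M$, and $L$ is generated by the involutions $d_x$ and $(1+qe_{xy})d_x$. List these involutions as $l_1,l_2,\dots$.

Define $f\in L^{\Z}$ by $f(2^i)=l_i$ and $f(n)=1$ otherwise. Let $G\le L^\Z\rtimes\Z$ be generated by $f$ and the shift. A nonzero integer has at most one expression as $2^i-2^j$, so the supports of two distinct translates of $f$ meet in at most one point. Their commutator is either trivial or supported at that point, with value $[l_i,l_j]$. Every point and every pair $i\ne j$ occurs. Conjugating by translates of $f$, we can conjugate this value by any $l_j$. Hence $G$ contains $N=\bigoplus_\Z M$ as a normal subgroup, and $G/N$ is a quotient of $(\Z/2\Z)\wr\Z$. So $G$ is elementary amenable, $\hirsch(G/N)=1$, and $\hirsch(G)\ge\hirsch(N)=\infty$.

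By \eqref{eq:perfect}, $N$ is an increasing union of subgroups $N_i$, each a finite power of some $UT_n(\Q)$, with $N_i\subseteq[N_{i+1},N_{i+1}]$. Let $I_i$ be the kernel of $C^*(N_i)\to C^*(N_i/[N_i,N_i])$. It has finite nuclear dimension by Theorem~\ref{thm:B}.

We claim that $I_i$ has no nonzero continuous trace subquotient. Let $\pi$ be an irreducible representation of $C^*(N_i)$ whose image contains the compact operators. Primitive ideals of C*-algebras of discrete nilpotent groups are maximal \cite{Pog}, so $\pi$ is finite-dimensional. The closure of $\pi(N_i)$ is a compact nilpotent Lie group. It is connected, since the divisible group $N_i$ has no nontrivial finite quotient. Hence it is a torus, and $\pi$ vanishes on $I_i$. This proves the claim.

It follows that $I_i+\C1$ has elementary dimension $0$, and nuclear dimension at most $3$ by Theorem~\ref{thm:main}(1). Since
\[
C^*(N_i)\subseteq I_{i+1}+\C1\subseteq C^*(N_{i+1}),
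\]
the algebra $C^*(N)$ is the inductive limit of the algebras $I_i+\C1$. Thus $\dimnuc(C^*(N))\le3$, and $\dimel(C^*(N))=0$ by Lemma~\ref{lem:dimel}(1). Finally, $C^*(G)$ is a twisted crossed product of $C^*(N)$ by $G/N$. Theorem~\ref{thm:A} gives $\dimnuc(C^*(G))\le5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Theorem~\ref{thm:A} gives (1)$\Rightarrow$(3).

For (3)$\Rightarrow$(2), let $H_1,H_2,\dots$ be subgroups of $G$. The algebra $c_0(\bigsqcup_nG/H_n)$ has nuclear dimension zero, and its crossed product by $G$ is Morita equivalent to $\bigoplus_nC^*(H_n)$. So $\sup_n\dimnuc(C^*(H_n))<\infty$.

Assume (2), with supremum $r$. Then $\Z^{r+1}$ is not a quotient of any subgroup of $G$. We claim that every elementary amenable group with this property has Hirsch length at most $r(r+3)/2$.

Suppose first that the Hirsch length is finite, and use the notation of Section~\ref{sec:hirsch}. Then $\hirsch(H/N)\le r$. A maximal abelian normal subgroup $V$ of $N/\Lambda$ has rank at most $r$ and is its own centralizer. So the quotient by $V$ acts faithfully and unipotently on $V\otimes\Q$, and has Hirsch length at most $r(r-1)/2$. This gives the claimed bound.

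In general, the claim holds for finite and abelian groups, and it passes to directed unions. It also passes to extensions: if it holds for the kernel and the quotient, then the extension has finite Hirsch length, and the previous paragraph applies. Hence it holds for all elementary amenable groups, and (1) follows.
\end{proof}

\end{document}
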